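\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmq}{Remark}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sS}{\mathsf{S}}

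\begin{document}
\title{Local Gibbs behavior for Riesz gases out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ Brownian particles on a torus of dimension $d\ge2$ with the repulsive Riesz interaction $|x|^{-s}$, $d-2<s<d$, in the regime where energy and entropy compete at the scale of neighboring particles. At every temperature, and for a class of initial data that includes independent particles, we prove that the gas is in local equilibrium along its mean-field flow. We also prove that local Gibbs states are propagated with relative entropy $o(N)$. Outside a countable set of temperatures, we deduce the convergence of the entropy and, for local Gibbs data, the first correction to the mean-field limit, which is driven by the thermodynamic pressure. For the Coulomb interaction $s=d-2$, $d\ge3$, we show that propagation of local Gibbs states fails.
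\end{abstract}

\tableofcontents

\section*{Introduction}

Seen through a microscopic window, a large system out of equilibrium should look like the equilibrium system with the same local density. For Ginzburg--Landau spins, this principle underlies the hydrodynamic limit of Guo, Papanicolaou and Varadhan [GPV]. Yau [Y] gave it a strong form: a local Gibbs state, that is, a slowly varying tilt of the Gibbs measure, stays within relative entropy $o(N)$ of such a state. Kosygina [K] and Fathi [F] showed that the dynamics also creates local Gibbs behavior, and that the microscopic entropy converges. Their proofs use the product structure of the equilibrium measure and logarithmic Sobolev inequalities. Brownian particles on a line with short-range repulsion were treated by Varadhan [V]. For long-range forces, the best known instance of the principle is Dyson's conjecture on the one-dimensional log-gas [D]. The local relaxation flow of Erd\H os, Schlein and Yau [ESY] approaches it through the convexity of the Hamiltonian on ordered configurations, which is special to dimension one.

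Here we consider Riesz gases in dimension $d\ge2$. The case $d=2$, $s=1$ describes classical electrons confined to a plane. The interaction is singular, nonconvex and not summable, and phase transitions are expected. The macroscopic evolution is known from the modulated energy method of Duerinckx and Serfaty [S] and the modulated free energy of Bresch, Jabin and Wang [BJW]. With the sharp commutator estimates of [RS2] and [HRS], these methods bound the modulated free energy by $CN$ in our normalization; see also [CRS]. But the microscopic arrangement of the particles is recorded exactly at order $N$, so this bound does not identify it. At equilibrium, the term of order $N$ was described by Lebl\'e and Serfaty [LS], and local laws were proved by Peilen and Serfaty [PS]. We know of no corresponding result along a nonstationary flow.

We prove four results on the dynamics, none of which assumes high temperature, mixing, or uniqueness of the infinite-volume state.
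\begin{itemize}
\item Local equilibrium is created from any datum with modulated free energy $O(N)$, and the entropy converges (Theorem \ref{creation}).
\item Local Gibbs states are propagated, so the free energy is determined at order $N$ at all times (Theorem \ref{propagation}).
\item For such data, the first correction to the mean-field density has size $N^{s/d-1}$ and solves a linear equation forced by the pressure (Theorem \ref{correction}).
\item Propagation fails at the Coulomb exponent (Theorem \ref{coulomb}).
\end{itemize}

The proofs use a splitting of the interaction into two scales, a finite-range variant of the one in [HRS]. The role of the logarithmic Sobolev inequality is played by a static result, Theorem \ref{static}: small Fisher information forces the local state to minimize the free energy. We prove it by resampling a large box. This is the classical route from the Dobrushin--Lanford--Ruelle equations to the variational principle [G], recently carried out for log-gases in [CL] and [BL]; see also [A]. We run it on the conditional densities of the $N$-particle law, which also bounds the entropy of that law. For propagation we follow Yau's strategy, but without large deviation estimates. Instead we show that the stress differs from the pressure by at most a constant times the energy lost in the local limit.

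Our results give no rates, and they assume that the mean-field solution is smooth and positive. For general initial data we obtain the local statistics and the entropy, but we do not prove convergence of the energy. In particular, we leave open whether Theorem \ref{correction} holds for independent initial positions.

Section 1 contains the definitions and the statements. The static theorem is proved in Section 2, and the results on the dynamics in Section 3.

\section*{Notation}
\begin{itemize}
\item[-] $\T^d=\R^d/\mathbb Z^d$, $d\ge2$, $s>0$ and $\alpha=d-s$. We always have $0<\alpha\le2$.
\item[-] $L=N^{1/d}$, $\varepsilon=L^{-\alpha}=N^{s/d-1}$, and $\beta>0$ is fixed.
\item[-] $\Ent(\cdot|\cdot)$ is the relative entropy.
\item[-] $\Pi^r$ is the Poisson process of intensity $r$ on $\R^d$. Point configurations are identified with counting measures.
\item[-] $\hat\psi(k)=\int\psi(z)e^{-ik\cdot z}dz$ and $\langle k\rangle=(1+|k|^2)^{1/2}$.
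\item[-] $Z$ denotes normalizing constants. The constants $C,c>0$ do not depend on $N$, and $a\asymp b$ means $cb\le a\le Cb$.
\end{itemize}

\section{Background and Main Results}

\subsection{The modulated free energy}

Let $\g$ be the function of mean zero on $\T^d$ whose nonzero Fourier modes are given by the Fourier transform of $|x|^{-s}$. It is smooth away from the origin, and $\g-|x|^{-s}$ is smooth near the origin. For $X=(x_1,\dots,x_N)$, the Hamiltonian and the Gibbs measure are
\[
H_N(X)=L^{-s}\sum_{i<j}\g(x_i-x_j),\qquad \mu_N(dX)=Z^{-1}e^{-\beta H_N(X)}dX .
\]
Thus neighboring particles have an interaction of order one. Given a smooth positive probability density $\rho$ on $\T^d$, the modulated energy is
\[
F_N(X,\rho)=\frac{L^{-s}}2\iint_{x\ne y}\g(x-y)\,\nu(dx)\nu(dy),\qquad \nu=\sum_i\delta_{x_i}-N\rho\,dx .
\]

\begin{defn}
The local Gibbs state with profile $\rho$ is
\[
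G^\rho(X)\,dX=Z^{-1}e^{-\beta F_N(X,\rho)}dX=Z^{-1}\exp\Big(\frac\beta\varepsilon\sum_i\g*\rho(x_i)\Big)\mu_N(dX).
\]
\end{defn}

As in [F], the tilt is the gradient of the macroscopic energy at the given profile. Up to a factor $\prod_i\rho(x_i)$, this is the modulated Gibbs measure of [RS1].

All $N$-particle densities $f$ below are symmetric probability densities with respect to $dX$. We set
\begin{gather*}
\cS_N(f)=\frac1N\int f\log f,\qquad
\cF_N(f,\rho)=\cS_N(f)+\frac\beta N\int F_N(\cdot,\rho)f,\\
\Phi_N(\rho)=-\frac1N\log\int e^{-\beta F_N(\cdot,\rho)},\qquad
I_N(f,\rho)=\frac1{NL^2}\int\Big|\nabla\log\frac f{G^\rho}\Big|^2f .
\end{gather*}
The last quantity is the Fisher information per particle in microscopic units. We have $\cS_N\ge0$ and
\begin{equation}\label{entfree}
\frac1N\Ent(f|G^\rho)=\cF_N(f,\rho)-\Phi_N(\rho).
\end{equation}
The mean of $F_N$ under $\rho^{\otimes N}$ is $-(2\varepsilon)^{-1}\int\rho\,\g*\rho\le0$. Hence
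\begin{equation}\label{iid}
\Phi_N(\rho)\le\cF_N(\rho^{\otimes N},\rho)\le\int\rho\log\rho .
\end{equation}

\subsection{Local equilibrium}

Let $m=d+1$. Fix a radial function $w$, positive in the open unit ball and zero outside it, with
\[
\hat w(k)\asymp\langle k\rangle^{-2m},\qquad|\nabla\hat w(k)|\le C\langle k\rangle^{-2m-1}.
\]
For example, multiply the Bessel kernel with Fourier transform $\langle k\rangle^{-2m}$ by $\chi*\chi$, where $\chi$ is a smooth radial bump, positive exactly on the open ball of radius $1/2$. We normalize $w$ so that $|z|^{-s}=g_R(z)+g^R(z)$, where
\[
g_R(z)=\int_0^Rr^{-s}w(z/r)\frac{dr}r,\qquad g^R(z)=\int_R^\infty r^{-s}w(z/r)\frac{dr}r .
\]
The kernel $g_R$ is nonnegative and has range $R$, while $g^R$ is bounded and positive definite. Put $\kappa_R=\int g_R$.

Let $P$ be the law of a stationary point process $\cC$ on $\R^d$ with intensity $r$. Its energy is
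\[
W(P)=\lim_{R\to\infty}\Big(\cU_R(P)-\frac{\kappa_Rr^2}2\Big),\qquad
\cU_R(P)=\frac12\E_P\sum_{x\in\cC\cap[0,1)^d}\ \sum_{y\in\cC-\delta_x}g_R(x-y).
\]
The limit exists in $(-\infty,+\infty]$ by Lemma \ref{spectral}. This is a variant of the intrinsic energy of [Le]. The entropy of $P$ is
\[
\sigma(P)=r\log r+\ent(P),\qquad
\ent(P)=\sup_\Lambda\frac{\Ent(P_\Lambda|\Pi^r_\Lambda)}{|\Lambda|},
\]
where $P_\Lambda$ is the restriction to a cube $\Lambda$. By superadditivity, the supremum is also the limit along dilates of any parallelepiped; see [GZ].

\begin{defn}
The free energy $\varphi(r)$ is the infimum of $\sigma(P)+\beta W(P)$ over stationary $P$ of intensity $r$. A minimizer is called an equilibrium state at density $r$.
\end{defn}

Let $\ff(y)$ be the infimum of $\ent(P)+yW(P)$ over processes of intensity one. This function is concave, and $-Cy\le\ff(y)\le0$, because $W$ is bounded below and $W(\Pi^1)=0$. With $y=\beta r^{s/d}$, a dilation gives
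\[
\varphi(r)=r\log r+r\ff(y).
\]
So $\varphi$ is locally Lipschitz, and differentiable outside a countable set. Using right derivatives at the exceptional points, define
\[
p(r)=r\varphi'(r)-\varphi(r)=r+\frac sd\,ry\,\ff'(y),\qquad
\bar\sigma(r)=r\log r+r\big(\ff(y)-y\ff'(y)\big).
\]
The pressure is $p/\beta$. If $\varphi$ is differentiable at $r$, then every equilibrium state at density $r$ has $\sigma(P)=\bar\sigma(r)$. Indeed, after dilation it provides an affine function touching $\ff$ from above at $y$.

Fix now a smooth positive function $\rho_t(x)$ on $[0,T]\times\T^d$ with $\int\rho_t=1$.

\begin{defn}
An admissible family is a sequence of probability measures $\lambda_N$ on $[0,T]$, together with densities $f_{N,t}$, measurable in $t$, such that $\sup_{N,t}\cF_N(f_{N,t},\rho_t)<\infty$. Draw $t$ from $\lambda_N$, $X$ from $f_{N,t}$, and an independent uniform point $\theta\in\T^d$. Set
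\[
\cC=\sum_i\sum_{j\in\mathbb Z^d}\delta_{L(x_i-\theta+j)} .
\]
A local limit is a subsequential limit in law of $(t,\theta,\cC)$, with the vague topology on configurations.
\end{defn}

Local limits exist because $\cC$ has intensity one. We write $\bE_N$ and $\bE$ for the expectations before and after the limit. In the limit, $P=P_{t,\theta}$ denotes the law of $\cC$ given $(t,\theta)$, and $\rho$ stands for $\rho_t(\theta)$.

\begin{thm}\label{static}
Let $d-2<s<d$ and $\beta>0$. Consider an admissible family with
\[
\int I_N(f_{N,t},\rho_t)\,\lambda_N(dt)\longrightarrow0,
\]
along a subsequence that has a local limit. Then

(a) $P_{t,\theta}$ is almost surely an equilibrium state at density $\rho_t(\theta)$;

(b) $\int\cS_N(f_{N,t})\,\lambda_N(dt)\to\bE\,\sigma(P)$.

\noindent Moreover, for every smooth positive probability density $\rho$,

(c) $\Phi_N(\rho)\to\Phi(\rho):=\int_{\T^d}\varphi(\rho)$.
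\end{thm}

Part (c) is the periodic counterpart of the free energy expansion of [LS]. We need it for our definition of $W$, and it follows quickly from (a) and (b).

\subsection{Langevin dynamics}

Let $b$ be a smooth vector field on $[0,T]\times\T^d$, possibly zero. We consider
\begin{equation}\label{sde}
dx_i=\Big(b(t,x_i)-\frac1N\sum_{j\ne i}\nabla\g(x_i-x_j)\Big)dt+\sqrt{\frac{2\varepsilon}\beta}\,dB_i .
\end{equation}
For $b=0$ this is the symmetric diffusion with Dirichlet form $\frac\varepsilon\beta\int|\nabla h|^2d\mu_N$, for which the diagonals have zero capacity. By Girsanov's theorem, \eqref{sde} therefore has a global solution without collisions for every absolutely continuous initial law. From now on, $f_{N,t}$ is its density at time $t$. We assume that $\rho$ is a smooth positive solution of the mean-field equation
\begin{equation}\label{mf}
\partial_t\rho+\dv(\rho u)=0,\qquad u=b-\nabla\g*\rho .
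\end{equation}

We call $\beta$ \emph{regular} if $\varphi$ is differentiable at $\rho_t(x)$ for almost every $(t,x)$. At most countably many level sets of $\rho$ have positive measure. So all but countably many $\beta$ are regular, and every $\beta$ is regular if all level sets are null.

\begin{thm}[Creation of local equilibrium]\label{creation}
Let $d-2<s<d$ and $\beta>0$, and assume that $\sup_N\cF_N(f_{N,0},\rho_0)<\infty$. Let $\lambda_N$ be uniform on $[0,T]$. Then, in every local limit, $P_{t,\theta}$ is an equilibrium state at density $\rho_t(\theta)$ for almost every $(t,\theta)$. If $\beta$ is regular, then also
\begin{equation}\label{entconv}
\int_0^T\Big|\frac1N\int f_{N,t}\log f_{N,t}-\int_{\T^d}\bar\sigma(\rho_t)\Big|\,dt\longrightarrow0 .
\end{equation}
\end{thm}

\begin{rmq}
By \eqref{iid}, this applies to $f_{N,0}=\rho_0^{\otimes N}$. That datum is at relative entropy of order $N$ from $G^{\rho_0}$, because $\ff<0$. To see the last point, put $n$ independent uniform points in each cell of a randomly shifted cubic grid with cells of volume $n$. The entropy is $O(n^{-1}\log n)$ and the energy is $-cn^{-s/d}$.
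\end{rmq}

\begin{thm}[Propagation of local Gibbs states]\label{propagation}
Under the assumptions of Theorem \ref{creation}, for every $\beta>0$ and $t\in[0,T]$,
\[
\limsup_{N\to\infty}\frac1N\Ent(f_{N,t}|G^{\rho_t})\le e^{Ct}\limsup_{N\to\infty}\frac1N\Ent(f_{N,0}|G^{\rho_0}),
\]
where $C$ depends only on $d$, $s$ and $u$. If $\Ent(f_{N,0}|G^{\rho_0})=o(N)$, then
\[
\sup_{t\le T}\frac1N\Ent(f_{N,t}|G^{\rho_t})\longrightarrow0,
\]
and $\cF_N(f_{N,t},\rho_t)\to\int\varphi(\rho_t)$ for every $t$.
\end{thm}

The temperature does not appear in \eqref{mf}. It appears at the next order, in
\[
\xi_N(t)=N^{1-s/d}\Big(\frac1N\sum_i\delta_{x_i(t)}-\rho_t\Big).
\]
Convergence of $\xi_N$ will mean convergence in probability against each smooth function.

\begin{thm}[Correction to the mean-field limit]\label{correction}
Let $d-2<s<d$ and let $\beta$ be regular. Assume that $\Ent(f_{N,0}|G^{\rho_0})=o(N)$ and that $\xi_N(0)$ converges to a deterministic distribution $\xi_0$. Then, for every $t$, $\xi_N(t)$ converges to the solution of
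\begin{equation}\label{lin}
\partial_t\xi+\dv\big(\xi u-\rho\,\nabla\g*\xi\big)=\frac1\beta\Delta p(\rho),\qquad\xi(0)=\xi_0 .
\end{equation}
Both assumptions on the data hold if $f_{N,0}=G^{\rho_0}$ and $\varphi$ is differentiable at $\rho_0(x)$ for almost every $x$. In that case $\xi_0$ has mean zero, and $\g*\xi_0+\beta^{-1}\varphi'(\rho_0)$ is constant.
\end{thm}

Equation \eqref{lin} is understood by duality, as in \eqref{dual} below.

A particle diffuses across the interparticle distance in a time of order $L^{\alpha-2}$. This time tends to zero exactly when $s>d-2$, and the next result shows that the restriction matters.

\begin{thm}[Failure in the Coulomb case]\label{coulomb}
Let $d\ge3$, $s=d-2$ and $\beta>0$. There are a smooth gradient field $b$, a smooth positive solution of \eqref{mf} with $\rho_0=1$, and a time $t>0$ such that, for $f_{N,0}=G^{\rho_0}$,
\[
\liminf_{N\to\infty}\frac1N\Ent(f_{N,t}|G^{\rho_t})>0 .
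\]
\end{thm}

\section{Proof of Theorem \ref{static}}

In this section we use the microscopic positions $z_i=Lx_i$ on the torus $L\T^d$, which has volume $N$. In these variables $\nu=\sum_i\delta_{z_i}-\rho(z/L)dz$.

Let $a_R(k)=\int_R^\infty r^\alpha\hat w(rk)\,dr/r$ be the Fourier transform of $g^R$, with $a_R(0)=+\infty$. The properties of $w$ give, with constants independent of $R$,
\begin{equation}\label{kernel}
\begin{gathered}
a_R(k)\asymp|k|^{-\alpha}\langle Rk\rangle^{\alpha-2m},\qquad|k||\nabla a_R(k)|\le Ca_R(k),\qquad g^R(0)=cR^{-s},\\
|z||\nabla g_R(z)|\le C|z|^{-s}1_{|z|\le R}\le Cg_{2R}(z).
\end{gathered}
\end{equation}
With sums over $k\in\frac{2\pi}L\mathbb Z^d\setminus\{0\}$, set
\[
g_L^R(z)=\frac1N\sum_ka_R(k)e^{ik\cdot z},\qquad
\|\nu\|_R^2=\frac1N\sum_ka_R(k)|\hat\nu(k)|^2,\qquad
U_R=\sum_{i<j}g_R(z_i-z_j).
\]
For $L>2R$ we have
\begin{equation}\label{split}
L^{-s}\g(z/L)=g_R(z)-\kappa_R/N+g_L^R(z).
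\end{equation}
Also $g^R_L(0)\to g^R(0)$, by convergence of Riemann sums.

\begin{prop}[Estimates on the modulated energy]\label{energy}
Let $0<\alpha\le2$, $R\ge1$ and $\cE=N+U_1+\|\nu\|_1^2$.

(i) For smooth $\psi$ on $\T^d$, $\ |\int\psi(z/L)\,d\nu|\le C\|\psi\|_{H^m}L^{-\alpha/2}\cE$.

(ii) For fixed $R$, uniformly in the configuration and in $\rho=\rho_t$,
\begin{equation}\label{expansion}
F_N=U_R+\frac12\|\nu\|_R^2-\frac N2\Big(\kappa_R\int\rho^2+g^R(0)\Big)+o(1)\cE .
\end{equation}
In particular, for large $N$, $\cE\le C(F_N+CN)$ and $U_R\le C_R\cE$.

(iii) For every cube $\Lambda$,
\[
\int_{L\T^d}\sup_{z+\Lambda}|\nabla g_L^R*\nu|^2\,dz\le C_\Lambda R^{\alpha-2}\|\nu\|_1^2 .
\]
\end{prop}

\begin{proof}
Since $1/a_1(k)\le CL^{-\alpha}\langle Lk\rangle^{2m}$, the Cauchy--Schwarz inequality bounds the integral in (i) by $C\|\psi\|_{H^m}L^{-\alpha/2}\sqrt N\|\nu\|_1$. This gives (i).

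For (ii), insert \eqref{split} in $F_N$ and write $\rho_L=\rho(\cdot/L)$. The kernel $g_R$ contributes
\[
U_R-\int g_R*\rho_L\,d\nu-\frac12\int\rho_L\,g_R*\rho_L .
\]
The middle term is $o(1)\cE$ by (i), and the last integral is $N\kappa_R\int\rho^2+o(N)$. The constant in \eqref{split} contributes $\kappa_R/2$, and $g_L^R$ contributes $\frac12\|\nu\|_R^2-\frac N2g_L^R(0)$.

For (iii), bound the supremum by a local $H^d$ norm and use Parseval's identity. By \eqref{kernel},
\[
|k|^2\langle k\rangle^{2d}a_R(k)\le C|k|^{2-\alpha}\langle Rk\rangle^{\alpha-2}\le CR^{\alpha-2},
\]
and $\|\nu\|_R\le\|\nu\|_1$.
\end{proof}

We turn to infinite volume. For a finite signed measure $\mm$ on $\R^d$ we write $\|\mm\|_R^2=\iint g^R(x-y)\,d\mm\,d\mm$. If $\ell\ge R$, then $1/a_R(k)\le C\ell^{-\alpha}\langle\ell k\rangle^{2m}$. Therefore
\begin{equation}\label{duality}
\Big|\int\psi\,d\mm\Big|^2\le C\|\mm\|_R^2\ \ell^{-\alpha}\sum_{j=0}^m\ell^{2j}\|\nabla^j\psi\|_{L^2}^2 .
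\end{equation}

Let $P$ be stationary with intensity $r$. If $\cU_1(P)=\infty$, then $W(P)=\infty$. Otherwise $P$ has finite local second moments, and all $\cU_R(P)$ are finite. In that case $\nu=\cC-r\,dz$ has a spectral measure $\sS$, defined by $\E_P|\int\psi\,d\nu|^2=\int|\hat\psi|^2d\sS$. Set
\[
\mathsf c(k)=\prod_{j=1}^d\frac1{1+k_j^2},\qquad
\mathsf v(\tau)=\int\mathsf c(\tau k)\,\sS(dk),\qquad
\eta_P(R)=\int_{R/2}^\infty\tau^\alpha\mathsf v(\tau)\frac{d\tau}\tau .
\]
Part (ii) of the next lemma says that cutting the process along the boundary of a cube creates little long-range energy.

\begin{lem}\label{spectral}
Assume that $\cU_1(P)<\infty$.

(i) For every $R$,
\begin{equation}\label{Wformula}
W(P)=\cU_R(P)-\frac{\kappa_Rr^2}2-\frac r2g^R(0)+\frac12\int a_R\,d\sS .
\end{equation}
The sum of the first three terms increases to $W(P)$ as $R\to\infty$.

(ii) Let $\alpha<2$. For a cube $\Lambda$ of side $\ell\ge R\ge2$,
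\[
\int a_R\,d\sS+\ell^{-d}\,\E_P\|1_\Lambda\nu\|_R^2\le C\eta_P(R).
\]
Moreover, $\eta_P(2)\le C\big(\E_P\,\cC([0,1]^d)^2+\int a_1\,d\sS\big)$.
\end{lem}

\begin{proof}
For $R'>R$, integrate the continuous positive definite function $g_{R'}-g_R$ against the covariance measure of $\nu$. This gives
\[
\int(a_R-a_{R'})\,d\sS=r\big(g^R(0)-g^{R'}(0)\big)+2(\cU_{R'}-\cU_R)-r^2(\kappa_{R'}-\kappa_R).
\]
Part (i) follows by monotone convergence.

For (ii), we have $\hat w\le C\mathsf c$, which bounds $\int a_R\,d\sS$. We also have $|\hat1_\Lambda(k)|^2\le C\ell^{2d}\mathsf c(\ell k)$. Since Cauchy densities form a convolution semigroup,
\[
\mathsf c(\tau\,\cdot)*\mathsf c(\ell\,\cdot)\le C\max(\tau,\ell)^{-d}\,\mathsf c\big(\min(\tau,\ell)\,\cdot\big).
\]
Consequently
\[
\E_P\|1_\Lambda\nu\|_R^2=(2\pi)^{-d}\int a_R*|\hat1_\Lambda|^2\,d\sS
\le C\ell^d\Big(\int_R^\ell\tau^\alpha\mathsf v(\tau)\frac{d\tau}\tau+\ell^\alpha\mathsf v(\ell)\Big).
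\]
This is at most $C\ell^d\eta_P(R)$, because $\mathsf v$ is nonincreasing.

Finally, $\mathsf c(\tau k)\le\langle\tau k\rangle^{-2}$, and $\mathsf c(\tau k)\le C\tau^{-2}\mathsf c(k)$ when $\tau,|k|\ge1$. As $\alpha<2$, it follows that
\[
\int_1^\infty\tau^\alpha\mathsf c(\tau k)\frac{d\tau}\tau\le C\big(a_1(k)+\mathsf c(k)\big).
\]
The integral $\int\mathsf c\,d\sS$ is controlled by the local second moment, since $\mathsf c$ is the Fourier transform of $2^{-d}e^{-\sum_j|z_j|}$.
\end{proof}

\begin{lem}\label{lsc}
Let $0<\alpha\le2$. In any local limit of an admissible family, $P$ is almost surely stationary with intensity $\rho$, and $\bE\,\cC([0,1]^d)^2<\infty$. Moreover,
\[
\bE\,\sigma(P)\le\liminf\int\cS_N(f_{N,t})\,\lambda_N(dt),\qquad
\bE\,W(P)\le\liminf\frac1N\bE_NF_N .
\]
\end{lem}

\begin{proof}
Proposition \ref{energy} gives $\bE_N\cE\le CN$. Since $g_1$ is bounded below near the origin, the local second moments of $\cC$ are bounded. A fixed translation of $\cC$ amounts to a shift of $\theta$ by $O(1/L)$, which gives stationarity. The intensity is identified by Proposition \ref{energy}(i) and uniform integrability.

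The relative entropy of the $N$-point process with respect to the unit Poisson process on $L\T^d$ is $N\cS_N+O(\log N)$. Use superadditivity over $\lfloor L/\ell\rfloor^d$ disjoint cubes of side $\ell$, and average over translations. By lower semicontinuity, the first lower limit is at least $\ell^{-d}\bE\Ent(P_\Lambda|\Pi^1_\Lambda)$. Letting $\ell\to\infty$ gives the lower bound $\bE(\sigma(P)-\rho+1)=\bE\sigma(P)$.

For the energy, drop $\|\nu\|_R^2$ from \eqref{expansion}, apply Fatou's lemma to $U_R$, and let $R\to\infty$ using Lemma \ref{spectral}(i).
\end{proof}

When $\alpha<2$, these two lemmas show that $\bE\eta_P(R)\to0$ as $R\to\infty$. They also give $\sS(\{0\})=0$, so $\cC(\Lambda)/|\Lambda|\to\rho$ in $L^2$ as the cube $\Lambda$ grows.

\begin{proof}[Proof of Theorem \ref{static}]
By Lemma \ref{lsc} and the inequality $\sigma(P)+\beta W(P)\ge\varphi(\rho)$, parts (a) and (b) both follow from
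\begin{equation}\label{goal}
\limsup\int\cS_N(f_{N,t})\,\lambda_N(dt)+\beta\,\bE W(P)\le\bE\varphi(\rho).
\end{equation}
Step 1 bounds the entropy by conditional entropies in boxes. Step 2 replaces the conditional laws by Gibbs kernels. Step 3 compares these with a nearly optimal state, and Step 4 proves (c).

\medskip
\noindent\textbf{Step 1: reduction to a box.}
Fix $\ell$ and choose $\ell_N\to\ell$ with $L/\ell_N\in\mathbb N$. Tile the torus by cubes of side $\ell_N$, one of which, $\Lambda$, has its corner at $L\theta$. Let $n$ be the number of particles in $\Lambda$ and $X_\Lambda$ their positions. Condition on $t$, on $\theta$, on the labels of these particles, and on the positions of all the others. Let $f_\Lambda$ and $\gamma_\Lambda$ be the conditional densities of $X_\Lambda$ under $f_{N,t}$ and $G^{\rho_t}$, relative to the uniform probability on $\Lambda^n$.

We apply the chain rule to $N\cS_N$, first revealing which cube contains each particle. By symmetry, an assignment with occupation numbers $(n_j)$ has probability at most $\prod_jn_j!/N!$. Under $dX$ it has probability $(\ell_N^d/N)^N$. By Stirling's bounds, the relative entropy of the assignment is at most the mean of
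\[
\sum_j\big[n_j\log(n_j/\ell_N^d)+1+\log(1+n_j)\big].
\]
Then reveal the positions cube by cube. By convexity, each conditional relative entropy increases if we condition on all the other cubes. Averaging over $t$ and $\theta$, we obtain
\begin{equation}\label{blocks}
\int\cS_N\,d\lambda_N\le\ell_N^{-d}\,\bE_N\Big[\log f_\Lambda(X_\Lambda)+n\log\frac n{\ell_N^d}+1+\log(1+n)\Big].
\end{equation}
As $N\to\infty$ and then $\ell\to\infty$, the contribution of the last three terms tends to $\bE\rho\log\rho$.

\medskip
\noindent\textbf{Step 2: the conditional densities.}
In this step constants may depend on $\ell$. For $Y\in\Lambda^n$ and $R'\ge1$, let
\[
E_{R'}(Y)=U_{R'}(Y)+\sum_{y\in Y}\ \sum_{z\in\cC\setminus\Lambda}g_{R'}(y-z).
\]
Replacing $X_\Lambda$ by $Y$ adds to $\nu$ a measure of total mass zero supported in $\Lambda$. Expanding $\|\nu\|_{R'}^2$ in the proof of Proposition \ref{energy}, we find
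\begin{equation}\label{oscill}
\osc_{Y\in\Lambda^n}(F_N-E_{R'})\le Cn\sup_\Lambda|\nabla g_L^{R'}*\nu|+Cn^2g_L^{R'}(0)+C_{R'}\frac nL .
\end{equation}

Call the conditioning $K$-\emph{good} if
\[
n\le K,\qquad\int U_1(Y)f_\Lambda(Y)\le K,\qquad K^{-1}\le\gamma_\Lambda\,e^{\beta U_1}\le K\ \text{ on }\Lambda^n .
\]
The probability of this event tends to one as $K\to\infty$, uniformly in $N$. This follows from \eqref{oscill} with $R'=1$ and Proposition \ref{energy}, because the probability of an exterior particle within distance $\delta$ of $\Lambda$ is $O(\delta)$.

We claim that
\begin{equation}\label{tv}
\|f_\Lambda-\gamma_\Lambda\|_{L^1}\longrightarrow0\quad\text{in probability}.
\end{equation}
Let $h=\sqrt{f_\Lambda/\gamma_\Lambda}$. Then $4\bE_N\int|\nabla h|^2\gamma_\Lambda=\ell_N^d\int I_N\,d\lambda_N\to0$. Since $d\ge2$, the configurations of $n$ distinct points of $\overline\Lambda$ form a connected set. On any compact subset of it, and for a $K$-good conditioning, $\gamma_\Lambda$ is bounded above and below. The Poincar\'e inequality, applied along a finite chain of overlapping boxes, shows that $h$ is close in $L^2$ to a constant there. By $K$-goodness, the compact subset can be chosen to carry almost all the mass of both $f_\Lambda$ and $\gamma_\Lambda$. Hence the constant is close to one, which proves \eqref{tv}. Up to this point, Step 2 is also valid for $\alpha=2$.

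Next we show that $\log_+f_\Lambda(X_\Lambda)$ is uniformly integrable. We may assume that $n\ge1$. Put $M=nd$ and $\omega=\min(1,\delta_0)^{s+1}$, where $\delta_0$ is the least distance from a particle in $\Lambda$ to any other particle. Let $n'$ be the number of particles within distance one of $\Lambda$, and let $\zeta_\Lambda=\nabla\log(f_\Lambda/\gamma_\Lambda)$. The weight $\omega$ cancels the singularity of the force. So each of the $M$ partial derivatives satisfies
\[
|\partial_j(\omega f_\Lambda)|\le Cf_\Lambda\Big(1+|\zeta_\Lambda|+n'+\sup_\Lambda|\nabla g^1_L*\nu|\Big).
\]
The diagonals have codimension at least two, so they are removable for $W^{1,1}$. Gagliardo's proof of the Sobolev inequality gives, for the uniform probability on $\Lambda^n$,
\[
\|\omega f_\Lambda\|_{M/(M-1)}\le A:=\|\omega f_\Lambda\|_1+\ell_N\max_j\|\partial_j(\omega f_\Lambda)\|_1 ,
\]
and $\bE_NA\le C$. It follows that $Q=\big(f_\Lambda\,\omega^MA^{-M}\big)^{1/(M-1)}(X_\Lambda)$ has mean at most one. Now
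\[
\log_+f_\Lambda(X_\Lambda)\le nd\,\big(\log_+A+\log_+Q+\log(1/\omega)\big).
\]
The variables $A$, $Q$ and $\omega^{-s/(s+1)}$ have bounded means, so the three logarithms are bounded in $L^6$. Since $n$ is bounded in $L^2$, the right side is bounded in $L^{3/2}$.

Finally, define the local function
\[
\Gamma_{R'}=-\beta E_{R'}(X_\Lambda)-\log\int_{\Lambda^n}e^{-\beta E_{R'}(Y)}\frac{dY}{|\Lambda|^n}.
\]
It is continuous in $\cC$ and in the side of $\Lambda$ at every simple configuration with no point on $\partial\Lambda$. By \eqref{tv}, \eqref{oscill} and Proposition \ref{energy}(iii), the difference $\log f_\Lambda(X_\Lambda)-\Gamma_{R'}$ tends to zero in probability as $N\to\infty$ and then $R'\to\infty$. Here we use $\alpha<2$. If $T_K$ denotes truncation to $[-K,K]$, uniform integrability gives
\begin{equation}\label{trunc}
\limsup_N\bE_N\log f_\Lambda(X_\Lambda)\le\limsup_{K\to\infty}\ \limsup_{R'\to\infty}\bE\,T_K(\Gamma_{R'}).
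\end{equation}

\medskip
\noindent\textbf{Step 3: resampling the box.}
We now work in the local limit, with $\nu=\cC-\rho\,dz$ and $2\le R\le\ell\le R'$. Unless indicated, constants do not depend on these three scales.

Fix $\delta>0$. Choose stationary processes $P^*=P^*_{t,\theta}$ of intensity $\rho$ with
\[
\sigma(P^*)+\beta W(P^*)\le\varphi(\rho)+\delta .
\]
By continuity of $\ff$, we can take them to be dilates of finitely many fixed processes. The choice is then measurable, and $\bE\eta_{P^*}(R)\to0$.

Given $(t,\theta)$, draw $Y^*$ from $P^*_\Lambda$, independently of $\cC$, and let $n^*$ be its cardinality. Form a configuration $Y$ of exactly $n$ points, either by keeping a uniformly chosen subset of $Y^*$ or by adding independent uniform points. Label it at random, and let $q$ be its density on $\Lambda^n$ given $(t,\theta,\cC)$. We write $\E_q$ for the corresponding conditional expectation. The Gibbs variational inequality reads
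\begin{equation}\label{gibbs}
\Gamma_{R'}\le\int q\log q+\beta\,\E_q\big[E_R(Y)-E_R(X_\Lambda)\big]+\beta\,\E_q|\Delta| ,
\end{equation}
where, with $\mm=Y-X_\Lambda$,
\[
\Delta=\int(g^R-g^{R'})*\nu\,d\mm+\frac12\iint(g^R-g^{R'})(x-y)\,d\mm\,d\mm .
\]
We used that $\mm$ has mass zero. We estimate the three terms of \eqref{gibbs} in turn.

\emph{The entropy.} Deleting or adding points as above preserves uniform laws. So convexity and the data processing inequality give
\begin{equation}\label{t1}
\int q\log q\le\Ent(P^*_\Lambda|\Pi^\rho_\Lambda)\le\ell^d\ent(P^*).
\end{equation}

\emph{The short-range energy.} Deleting points lowers $U_R$. Adding points raises it on average by at most $\kappa_R\ell^{-d}n(n-n^*)_+$. This has mean $o(\ell^d)$, since $n/\ell^d$ and $n^*/\ell^d$ both tend to $\rho$ in $L^2$. Given $(t,\theta,\cC)$, the intensity of $Y$ is at most $\rho+n/\ell^d$. So the interaction of $Y$ with the exterior has mean at most $C_R\ell^{d-1}$. Since $E_R(X_\Lambda)\ge U_R(X_\Lambda)$, we obtain
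\begin{equation}\label{t2}
\limsup_{\ell\to\infty}\ell^{-d}\,\bE\big[E_R(Y)-E_R(X_\Lambda)\big]\le\bE\big[\cU_R(P^*)-\cU_R(P)\big].
\end{equation}

\emph{The long-range energy.} Let $\eta(R)=\bE\eta_P(R)+\bE\eta_{P^*}(R)+R^{-s}$, which tends to zero. We shall show that
\begin{equation}\label{t3}
\bE|\Delta|\le C\ell^d\eta(R).
\end{equation}
Put $\nu^*=Y^*-\rho1_\Lambda$ and $\vartheta=\min(1,n/n^*)$, with $\vartheta=1$ if $n^*=0$. Given $Y^*$ and $(t,\theta,\cC)$, the mean of $Y-\rho1_\Lambda$ is
\[
\bar\nu=\vartheta\nu^*+\big(\nu(\Lambda)-\vartheta\nu^*(\Lambda)\big)\ell^{-d}1_\Lambda .
\]
The conditional mean of $\|Y-\rho1_\Lambda\|_R^2$ is at most $\|\bar\nu\|_R^2+ng^R(0)$. When points are added, this follows from independence. When they are deleted, it holds because $g^R\ge0$ and each pair is kept with probability at most $\vartheta^2$.

Let $\chi$ be a smooth cutoff at scale $\ell$, equal to one on $\Lambda$ and supported in the concentric cube $3\Lambda$. By \eqref{duality} with $\psi=\chi$, we have $\nu(\Lambda)^2\le C\ell^s\|1_\Lambda\nu\|_R^2$, and likewise for $\nu^*$. Also $\|\ell^{-d}1_\Lambda\|_R^2\le C\ell^{-s}$. Lemma \ref{spectral}(ii) therefore gives
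\begin{equation}\label{mbound}
\bE\|\mm\|_R^2\le C\ell^d\eta(R).
\end{equation}
This bounds the quadratic term of $\Delta$.

In the linear term, split the kernel at scale $\ell$. The part $g^R-g^\ell$ has range $\ell$, and its Fourier transform lies between $0$ and $a_R$. Its contribution is thus at most $\|1_{3\Lambda}\nu\|_R\|\mm\|_R$, which has mean at most $C\ell^d\eta(R)$.

For the remaining part, let $h=(g^\ell-g^{R'})*\nu$ and let $\bar h$ be its average on $3\Lambda$. Since $\mm$ has mass zero, $\int h\,d\mm=\int\chi(h-\bar h)\,d\mm$. By \eqref{duality} and the Poincar\'e inequality,
\[
\Big|\int h\,d\mm\Big|^2\le C\|\mm\|_R^2\,J,\qquad J=\ell^{-\alpha}\sum_{j=1}^m\ell^{2j}\int_{3\Lambda}|\nabla^jh|^2 .
\]
Using \eqref{kernel},
\[
\bE J\le C\ell^{d-\alpha}\,\bE\int|\ell k|^2\langle\ell k\rangle^{2m-2}a_\ell^2\,d\sS\le C\ell^d\,\bE\int a_\ell\,d\sS\le C\ell^d\eta(R).
\]
Together with \eqref{mbound}, this proves \eqref{t3}.

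The first two terms on the right of \eqref{gibbs} are integrable and do not depend on $R'$, and the third is nonnegative. So we may insert \eqref{gibbs} in \eqref{trunc} and remove the truncation. Combining \eqref{blocks}, \eqref{t1}, \eqref{t2} and \eqref{t3}, and letting $\ell\to\infty$, we get
\[
\limsup\int\cS_N\,d\lambda_N\le\bE\big[\sigma(P^*)+\beta\,\cU_R(P^*)-\beta\,\cU_R(P)\big]+C\eta(R).
\]
The processes $P$ and $P^*$ have the same intensity. By \eqref{Wformula}, the right side tends to $\bE[\sigma(P^*)+\beta W(P^*)-\beta W(P)]$ as $R\to\infty$. Letting $\delta\to0$ proves \eqref{goal}.

\medskip
\noindent\textbf{Step 4: proof of (c).}
Fix $\rho$, and regard $\Phi_N$ and $\Phi$ as functions of $\beta$. They are concave, and $-C\beta\le\Phi_N\le\int\rho\log\rho$. Let $\Phi_\infty$ be a locally uniform subsequential limit of $\Phi_N$ on $(0,\infty)$. For almost every $\beta$, concavity gives
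\[
\cS_N(G^\rho)=\Phi_N-\beta\Phi_N'\longrightarrow\Phi_\infty-\beta\Phi_\infty' .
\]
On the other hand, $G^\rho$ is admissible and has zero Fisher information. By (a) and (b), for almost every $\beta$ the same limit equals $\int\bar\sigma(\rho)=\Phi-\beta\Phi'$. Hence $(\Phi_\infty-\Phi)/\beta$ is a constant $D$. Lemma \ref{lsc} and \eqref{iid} give
\[
0\le D\le-\frac1\beta\int\rho\,\ff(\beta\rho^{s/d})\qquad\text{for every }\beta>0 .
\]

It remains to check that $\ff(y)/y\to0$ as $y\to0$. Choose $P_y$ with $\ent(P_y)+yW(P_y)\le\ff(y)+y^2$. Then $\ent(P_y)\le Cy$, so $P_y$ converges to $\Pi^1$ on every cube by Pinsker's inequality. Fatou's lemma and \eqref{Wformula} give $\liminf W(P_y)\ge-g^R(0)/2$ for every $R$. Thus $\ff(y)/y\to0$ and $D=0$.
\end{proof}

\section{Application to Langevin Dynamics}

We return to macroscopic variables, keeping the notation $z_i=Lx_i$. For a smooth vector field $v$ on $\T^d$, define the stress
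\[
\cA[v]=\frac{\beta L^{-s}}2\iint_{x\ne y}\big(v(x)-v(y)\big)\cdot\nabla\g(x-y)\,\nu(dx)\nu(dy)-\sum_i\dv v(x_i).
\]
Writing $\sum_i\delta_{x_i}=\nu+N\rho$ and symmetrizing, we obtain
\begin{equation}\label{loop}
\sum_i\big(\beta\,v(x_i)\cdot\nabla_iF_N-\dv v(x_i)\big)=\cA[v]-\frac\beta\varepsilon\int\g*\dv(\rho v)\,d\nu .
\end{equation}

\subsection{Proof of Theorem \ref{creation}}

The first lemma is a commutator estimate in the spirit of [RS2] and [HRS]. We need a version that keeps the short-range term explicit.

\begin{lem}\label{commutator}
Let $0<\alpha\le2$, $R\ge1$ and $z_{ij}=z_i-z_j$. Then
\[
\Big|\cA[v]-\beta\sum_{i<j}\big(Dv(x_i)z_{ij}\big)\cdot\nabla g_R(z_{ij})-N\int\Big(\frac{\beta\kappa_R}2\rho^2-\rho\Big)\dv v\Big|\le C_v\beta\|\nu\|_R^2+o(1)\cE .
\]
The constant $C_v$ depends only on $d$, $s$ and finitely many derivatives of $v$. In particular, $|\cA[v]|\le C\cE$.
\end{lem}

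\begin{proof}
Set $V(z)=Lv(z/L)=\sum_jV_je^{ij\cdot z}$ and use \eqref{split}. The contribution of $g_L^R$ is bounded by
\[
\frac\beta N\sum_{k,l\ne0}|V_{k-l}|\,|k\,a_R(k)-l\,a_R(l)|\,|\hat\nu(k)||\hat\nu(l)| .
\]
We have
\[
|k\,a_R(k)-l\,a_R(l)|\le C|k-l|\,\langle L(k-l)\rangle^{m}\sqrt{a_R(k)a_R(l)} .
\]
If $|k-l|\le|k|/2$, this follows from the mean value theorem and \eqref{kernel}. Otherwise $|k|$ and $|l|$ both lie in $[2\pi/L,3|k-l|]$, so the ratio of $a_R(k)$ and $a_R(l)$, in either order, is at most $C\langle L(k-l)\rangle^{2m}$. Since $\sum_j|V_j||j|\langle Lj\rangle^m\le C_v$, Young's inequality gives the bound $C_v\beta\|\nu\|_R^2$.

The contribution of $g_R$ is $\beta$ times
\[
\sum_{i<j}\big(V(z_i)-V(z_j)\big)\cdot\nabla g_R(z_{ij})-\int q\,d\nu-\frac12\int q\rho_L ,
\]
where $q(z)=\int(V(z)-V(y))\cdot\nabla g_R(z-y)\rho_L(y)\,dy$. A Taylor expansion of the sum produces an error $O(R/L)U_{2R}$. As a function of $z/L$, $q$ is bounded in $H^m$ and tends uniformly to $-\kappa_R\rho\dv v$. We conclude by applying Proposition \ref{energy}(i) to $q$ and to $\dv v$.
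\end{proof}

The second lemma is the modulated free energy inequality of [BJW], in the form given in [RS1].

\begin{lem}\label{dissipation}
Let $0<\alpha\le2$, and abbreviate $\cF_N(t)=\cF_N(f_{N,t},\rho_t)$ and $I_N(t)=I_N(f_{N,t},\rho_t)$. If $\cF_N(0)<\infty$, then for $t_0\le t_1$,
\begin{equation}\label{H}
\cF_N(t_1)+\frac{L^{2-\alpha}}\beta\int_{t_0}^{t_1}I_N(t)\,dt\le\cF_N(t_0)+\frac1N\int_{t_0}^{t_1}\E\,\cA[u_t]\,dt .
\end{equation}
\end{lem}

\begin{proof}
Let $h$ be the density of the law with respect to $\mu_N$. The usual entropy inequality for a symmetric diffusion with a bounded drift is
\[
\Big[\int h\log h\,d\mu_N\Big]_{t_0}^{t_1}\le\int_{t_0}^{t_1}\!\!\int\Big(-\frac\varepsilon\beta\frac{|\nabla h|^2}h+\sum_ib(t,x_i)\cdot\nabla_ih\Big)d\mu_N\,dt .
\]
For bounded data it follows from the chain rule for the solution in $L^2(H^1(\mu_N))$. It extends to data of finite entropy by truncation, since $\sqrt h$ then converges strongly and $\nabla\sqrt h$ weakly in $L^2$.

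The logarithm of $G^{\rho_t}/\mu_N$ is smooth. Use it as a test function in the Fokker--Planck equation and subtract. With $\zeta=\nabla\log(f_{N,t}/G^{\rho_t})$, we have $b-\frac\varepsilon\beta\nabla_i\log h=u-\frac\varepsilon\beta\zeta_i$ at $x_i$, and the result is
\[
N\big[\cF_N\big]_{t_0}^{t_1}\le\int_{t_0}^{t_1}\E\Big[-\frac\varepsilon\beta|\zeta|^2+\sum_iu(x_i)\cdot\zeta_i+\beta\,\partial_tF_N\Big]dt .
\]
By integration by parts, the middle term has the same mean as the left side of \eqref{loop} with $v=u$. Cutoffs of the form $\chi(H_N/K)$ justify this, because $|\sum_iu(x_i)\cdot\nabla_iH_N|\le C_N(1+|H_N|)$. Finally, $\partial_tF_N=\varepsilon^{-1}\int\g*\dv(\rho u)\,d\nu$ by \eqref{mf}. This cancels the last term of \eqref{loop}.
\end{proof}

By Lemma \ref{commutator} and Proposition \ref{energy}, $\E|\cA[u_t]|\le CN(\cF_N(t)+C)$. Gronwall's lemma gives
\begin{equation}\label{apriori}
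\sup_{t\le T}|\cF_N(t)|\le C,\qquad\int_0^TI_N(t)\,dt\le CL^{\alpha-2}.
\end{equation}
The first assertion of Theorem \ref{creation} now follows from Theorem \ref{static}(a).

Suppose that \eqref{entconv} fails. The integrand is bounded. So, along a subsequence, there are sets $J_N\subset[0,T]$ of measure at least $c$ on which $\cS_N(f_{N,t})-\int\bar\sigma(\rho_t)$ has a fixed sign and absolute value at least $c$. Take $\lambda_N$ uniform on $J_N$. After a further extraction, the densities of $\lambda_N$ converge weak-$*$ in $L^\infty$ and there is a local limit. Theorem \ref{static} applies by \eqref{apriori}. Since $\beta$ is regular, the $\lambda_N$-averages of $\cS_N(f_{N,t})$ and of $\int\bar\sigma(\rho_t)$ both tend to $\bE\bar\sigma(\rho)$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{propagation}}

The stress is not a bounded local observable, so its limit cannot be read off from the local limit. The next proposition bounds the error \emph{linearly} by the lost energy. This is what allows a Gronwall argument to close.

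\begin{prop}\label{stress}
Consider an admissible family with a local limit in which $P$ is almost surely an equilibrium state, and suppose that $N^{-1}\bE_NF_N\to\bE W(P)+D$. Let $v$ be a smooth vector field on $[0,T]\times\T^d$. Assume that, almost surely, $\varphi$ is differentiable at $\rho_t(\theta)$ or $\dv v_t(\theta)=0$. Then
\[
\limsup\Big|\frac1N\bE_N\cA[v_t]+\bE\big[p(\rho)\dv v\big]\Big|\le C_v\,\beta D .
\]
\end{prop}

\begin{proof}
We first compute the stress of an equilibrium state $P$ at density $r$. For a matrix $A$, set
\[
\Sigma_R(A)=\frac12\E_P\sum_{x\in\cC\cap[0,1)^d}\sum_{y\ne x}A(x-y)\cdot\nabla g_R(x-y)+\frac{\kappa_Rr^2}2\tr A .
\]
Let $P_\tau$ be the image of $P$ under $e^{\tau A}$, and let $j=e^{\tau\tr A}$. Then $P_\tau$ has intensity $r/j$, and $j\sigma(P_\tau)=\sigma(P)-\tau r\tr A$. By \eqref{Wformula},
\[
jW(P_\tau)=\frac12\E_P\sum_{x}\sum_{y\neq x}g_R\big(e^{\tau A}(x-y)\big)-\frac{\kappa_Rr^2}{2j}-\frac r2g^R(0)+\frac1{2j}\int a_R\big(e^{-\tau A^{\mathsf T}}k\big)\,\sS(dk),
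\]
with the same range of summation. By \eqref{kernel} and dominated convergence, this is differentiable at $\tau=0$, with derivative $\Sigma_R(A)+O(|A|\int a_R\,d\sS)$.

The function $j\big(\sigma(P_\tau)+\beta W(P_\tau)-\varphi(r/j)\big)$ is nonnegative and vanishes at $\tau=0$. If $\varphi$ is differentiable at $r$, or if $\tr A=0$, its derivative exists there and must be zero. Thus
\begin{equation}\label{virial}
\big|\beta\Sigma_R(A)-r\tr A+p(r)\tr A\big|\le C\beta|A|\int a_R\,d\sS .
\end{equation}

Now pass to a subsequence along which the following limits exist for all dyadic $R$:
\[
D_R=\lim\frac1N\bE_NU_R-\bE\,\cU_R(P)\ge0,\qquad D^R=\lim\frac1{2N}\bE_N\|\nu\|_R^2\ge0 .
\]
Comparing \eqref{expansion} with \eqref{Wformula}, we get
\[
D_R+D^R=D+\frac12\,\bE\int a_R\,d\sS\longrightarrow D\qquad(R\to\infty).
\]
By \eqref{kernel}, both kernels $C_vg_{2R}(z)\pm(Dv\,z)\cdot\nabla g_R(z)$ are nonnegative, for a constant $C_v$ independent of $R$. Apply Fatou's lemma to both. It shows that, in the limit, the mean per particle of the pair sum in Lemma \ref{commutator} differs from its value under the local limit by at most $C_vD_{2R}$. Hence
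\[
\limsup\Big|\frac1N\bE_N\cA[v_t]-\bE\big[\beta\Sigma_R(Dv)-\rho\dv v\big]\Big|\le C_v\beta(D_{2R}+D^R).
\]
We conclude by using \eqref{virial} and letting $R\to\infty$.
\end{proof}

The derivatives of $\rho$ vanish almost everywhere on each of its level sets in $[0,T]\times\T^d$. By \eqref{mf}, so does $\dv u$. Since $\varphi$ has only countably many points of nondifferentiability, $u$ satisfies the hypothesis of Proposition \ref{stress} for Lebesgue measure, whatever the value of $\beta$. The chain rule for Lipschitz functions also gives
\begin{equation}\label{chain}
\Phi(\rho_\tau)-\Phi(\rho_0)=-\int_0^\tau\!\!\int p(\rho)\dv u .
\end{equation}

Set $h_N(t)=\cF_N(t)-\Phi(\rho_t)$ and $h(t)=\limsup h_N(t)$. These functions are bounded, by \eqref{apriori}. By \eqref{entfree} and Theorem \ref{static}(c), $h(t)=\limsup N^{-1}\Ent(f_{N,t}|G^{\rho_t})$.

Fix $\tau>0$ and let $\lambda_N$ be uniform on $[0,\tau]$. Take a subsequence along which $h_N(\tau)\to h(\tau)$, a local limit exists, and $N^{-1}\bE_NF_N$ converges. Theorem \ref{static}(a) and (b) identify the lost energy, and Fatou's lemma bounds it:
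\[
\tau\beta D=\lim\int_0^\tau h_N\le\int_0^\tau h .
\]
Proposition \ref{stress}, \eqref{H} and \eqref{chain} then give
\[
h(\tau)\le h(0)+C_u\int_0^\tau h(t)\,dt .
\]
Gronwall's lemma proves the first assertion.

Suppose that $h(0)=0$, so that $h_N(t)\to0$ for every $t$. By \eqref{H}, $h_N(t_1)\le h_N(t_0)+C(t_1-t_0)$ for $t_0\le t_1$. Hence $\limsup_N\sup_th_N(t)\le0$. Moreover, if $t_N\to t$, then Lemma \ref{lsc}, applied to the local Gibbs states with $\lambda_N=\delta_{t_N}$, gives $\liminf\Phi_N(\rho_{t_N})\ge\Phi(\rho_t)$. Uniform convergence now follows from \eqref{entfree}. \qed

\subsection{Proof of Theorem \ref{correction}}

We first show that, for every smooth $v$ and every $\tau\in(0,T]$,
\begin{equation}\label{L1}
\E|\Theta_N|\longrightarrow0,\qquad\Theta_N=\int_0^\tau\Big(\frac1N\cA[v_t]+\int p(\rho_t)\dv v_t\Big)dt .
\end{equation}
Let $f'_{N,t}$ be any densities with $\sup_t\Ent(f'_{N,t}|G^{\rho_t})=o(N)$, and let $\lambda_N$ be uniform on $[0,\tau]$. By Theorem \ref{static}(c) and Lemma \ref{lsc}, every local limit consists of equilibrium states, and $D=0$. Proposition \ref{stress} then shows that the mean of $\Theta_N$, computed with these marginals, tends to zero.

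This applies to $f_{N,t}$, by Theorem \ref{propagation}. It also applies to the marginals of the path measure reweighted by a factor proportional to $1+1_{\{\Theta_N>0\}}$. Indeed, these marginals are symmetric and bounded by $2f_{N,t}$, so their relative entropy is at most $2\Ent(f_{N,t}|G^{\rho_t})+C$. Therefore $\E\Theta_N\to0$ and $\E(\Theta_N)_+\to0$, which proves \eqref{L1}.

Given a smooth function $\psi_\tau$, solve backward in time
\[
\partial_t\psi+u\cdot\nabla\psi+\g*\dv(\rho\nabla\psi)=0 .
\]
The operator $-\g*\dv(\rho\nabla\cdot)$ is pseudodifferential, with positive principal symbol $c\rho|k|^{2-\alpha}$. G\aa rding's inequality gives energy estimates in every Sobolev space, so there is a unique smooth solution. The solution of \eqref{lin} is defined by
\begin{equation}\label{dual}
\xi(\tau)(\psi_\tau)=\xi_0(\psi_0)+\frac1\beta\int_0^\tau\!\!\int p(\rho)\Delta\psi .
\end{equation}

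The drift in \eqref{sde} equals $u(t,x_i)-\varepsilon\nabla_iF_N$, and $\xi_N=\nu/(N\varepsilon)$. It\^o's formula and \eqref{loop} give the exact identity
\[
\xi_N(\tau)(\psi_\tau)=\xi_N(0)(\psi_0)-\frac1{\beta N}\int_0^\tau\cA[\nabla\psi_t]\,dt+\frac1N\sqrt{\frac2{\beta\varepsilon}}\sum_i\int_0^\tau\nabla\psi_t(x_i)\cdot dB_i .
\]
The last term has variance at most $C/(N\varepsilon)=CL^{-s}$. By \eqref{L1}, the right side converges in probability to that of \eqref{dual}.

It remains to identify $\xi_0$ under $G^{\rho_0}$. The argument for \eqref{L1}, with $\lambda_N=\delta_0$, shows that $\cA[v]/(\beta N)$ converges in $L^1$ to $y=-\beta^{-1}\int p(\rho_0)\dv v$. Let $Y_N=\xi_N(0)(\g*\dv(\rho_0v))$. Multiply \eqref{loop} by $\tanh(Y_N-y)$ and integrate by parts against $G^{\rho_0}$. This is a loop equation, and it gives
\[
\Big|\E\big[\tanh(Y_N-y)\,(\cA[v]-\beta NY_N)\big]\Big|\le\E\Big|\sum_iv(x_i)\cdot\nabla_iY_N\Big|\le\frac C\varepsilon=o(N).
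\]
Hence $\E[(Y_N-y)\tanh(Y_N-y)]\to0$, so $Y_N\to y$ in probability. By the chain rule, $y=-\beta^{-1}\int\varphi'(\rho_0)\dv(\rho_0v)$. Every smooth function of mean zero has the form $\g*\dv(\rho_0v)$, so this determines $\xi_0$ as stated. \qed

\subsection{Proof of Theorem \ref{coulomb}}

We stretch the gas quickly, and show that the correlations of close pairs keep a trace of the stretching. Let $v(x)=\sin(2\pi x^{1})e_1$, where $x^1$ is the first coordinate. Let $\Psi_\tau$ be its flow, and let $\varrho_\tau$ be the image of Lebesgue measure under $\Psi_\tau$. Choose a smooth nondecreasing function $\vartheta$ with $\vartheta(0)=0$ and $\vartheta=1$ on $[1,\infty)$. For an integer $k\ge2$ and $t\in[0,1]$, set
\[
\rho_t=\varrho_{\vartheta(kt)},\qquad u_t=k\vartheta'(kt)\,v,\qquad b=u+\nabla\g*\rho .
\]
Then \eqref{mf} holds and $b$ is a gradient.

Suppose that the conclusion fails at $t=1/k$ for every $k$. We can then choose $N=N_k\to\infty$ such that $\Ent(f_{N,1/k}|G^{\varrho_1})\le N/k$. Since $\int k\vartheta'(kt)\,dt=1$, Lemmas \ref{commutator} and \ref{dissipation} give, uniformly in $k$,
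\[
\sup_t\cF_N(t)\le C,\qquad\int_0^{1/k}I_N\le C,\qquad\int_{1/k}^1I_N\le\frac\beta k .
\]
In particular $\int_0^1\sqrt{I_N}\le Ck^{-1/2}$. Take a local limit with $\lambda_N$ uniform on $[1/2,1]$, where the profile is $\varrho_1$.

\medskip
\noindent\textbf{Step 1: the local state is transported.}
Consider observables
\[
O(X)=\int\chi\Big(\theta,\int\psi_1\,d\cC,\dots,\int\psi_j\,d\cC\Big)d\theta ,
\]
with $\chi$ and the $\psi_i$ smooth and compactly supported. They satisfy $|\nabla O|\le CL/\sqrt N$. Let $O_t=O\circ\Psi_{1-\vartheta(kt)}$, the flow acting on each particle. This function is transported by $u$, so
\[
\Big|\frac d{dt}\E O_t\Big|=\frac\varepsilon\beta\,\big|\E[\zeta\cdot\nabla O_t]\big|\le C\varepsilon L^2\sqrt{I_N(t)}=C\sqrt{I_N(t)} .
\]
Hence $(\theta,\cC)$ has the same limit law as under the image of $G^{\rho_0}=\mu_N$ by $\Psi_1$.

\medskip
\noindent\textbf{Step 2: an upper bound on close pairs.}
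We use a mean value argument, as in the isotropic averaging of Thoma [T]. Under $\mu_N$, the density $q$ of $z_1$ given the other particles is proportional to $e^{-\beta V}$, where $V(z)=\sum_{j\ge2}L^{-s}\g((z-z_j)/L)$. On the ball $B(z_2,2)$, the function $V-|\cdot-z_2|^{-s}$ has Laplacian at most $C$. For $|z-z_2|<1$, it follows that $V(z)$ exceeds its average on $B(z,1)$ by at least $|z-z_2|^{-s}-C$. Jensen's inequality gives
\[
q(z)\le Ce^{-\beta|z-z_2|^{-s}}\int_{B(z_2,2)}q .
\]
By Proposition \ref{energy}, the mean number of pairs at distance at most $2$ is $O(N)$. So the two-point correlation function of $\mu_N$, in microscopic units, is at most $Ce^{-\beta|z-z'|^{-s}}$ for $|z-z'|<1$.

Near $\{x^1=0\}$, the map $\Psi_1$ stretches the direction $e_1$ by a factor larger than $4$. By Step 1, there is therefore a nonempty open set $\Omega\subset\T^d$ with the following property. On the event $\{\theta\in\Omega\}$, the two-point correlation function of the local limit is at most
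\begin{equation}\label{upper}
C\exp\big(-2^s\beta|z-z'|^{-s}\big)
\end{equation}
whenever $z-z'$ is small and lies in a fixed open cone around $e_1$.

\medskip
\noindent\textbf{Step 3: a lower bound on close pairs.}
Choose $\ell$ with $\ell^d\min\varrho_1>1$. By Lemma \ref{lsc}, the event $\{\theta\in\Omega,\ n\ge2\}$ has positive limiting probability. For large $K$, this remains true if we also require a $K$-good conditioning, in the sense of Step 2 of Section 2. On that event $\gamma_\Lambda\ge K^{-1}e^{-\beta U_1}$. Integrating out $n-2$ particles with Jensen's inequality, we see that the density of a pair under $\gamma_\Lambda$ is at least $c\,e^{-\beta|z-z'|^{-s}}$.

Since $\int I_N\,d\lambda_N\to0$, the convergence \eqref{tv} holds; recall that its proof allows $\alpha=2$. So, on $\{\theta\in\Omega\}$, the two-point correlation function of the local limit is at least $c\,e^{-\beta|z-z'|^{-s}}$ on $\Lambda\times\Lambda$. This contradicts \eqref{upper} as $z-z'\to0$. \qed

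\section*{Bibliography}
{\small
\begin{itemize}
\item[{[A]}] Assiotis, T., Uniqueness for DLR equations of $\mathsf{Sine}_\beta$. arXiv:2609.06832.
\item[{[BJW]}] Bresch, D., Jabin, P.-E. and Wang, Z., Modulated free energy and mean field limit. \textit{S\'eminaire Laurent Schwartz} (2019--2020).
\item[{[BL]}] Boursier, J. and Lebl\'e, T., Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174.
\item[{[CL]}] Chabredier, S. and Lebl\'e, T., DLR variational principle for the one-dimensional log-gas and another proof of existence of $\mathrm{Sine}_\beta$. arXiv:2611.19271.
\item[{[CRS]}] Chodron de Courcel, A., Rosenzweig, M. and Serfaty, S., Sharp uniform-in-time mean-field convergence for singular periodic Riesz flows. arXiv:2304.05315.
\item[{[D]}] Dyson, F. J., A Brownian-motion model for the eigenvalues of a random matrix. \textit{J. Math. Phys.} \textbf{3} (1962), 1191--1198.
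\item[{[ESY]}] Erd\H os, L., Schlein, B. and Yau, H.-T., Universality of random matrices and local relaxation flow. \textit{Invent. Math.} \textbf{185} (2011), 75--119.
\item[{[F]}] Fathi, M., A two-scale approach to the hydrodynamic limit, Part II: local Gibbs behavior. \textit{ALEA} \textbf{10} (2013), 625--651.
\item[{[G]}] Georgii, H.-O., \textit{Gibbs Measures and Phase Transitions}. De Gruyter, second edition, 2011.
\item[{[GPV]}] Guo, M. Z., Papanicolaou, G. C. and Varadhan, S. R. S., Nonlinear diffusion limit for a system with nearest neighbor interactions. \textit{Commun. Math. Phys.} \textbf{118} (1988), 31--59.
\item[{[GZ]}] Georgii, H.-O. and Zessin, H., Large deviations and the maximum entropy principle for marked point random fields. \textit{Probab. Theory Related Fields} \textbf{96} (1993), 177--204.
\item[{[HRS]}] Hess-Childs, E., Rosenzweig, M. and Serfaty, S., A sharp commutator estimate for all Riesz modulated energies. arXiv:2511.13461.
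\item[{[K]}] Kosygina, E., The behavior of the specific entropy in the hydrodynamic scaling limit for the Ginzburg--Landau model. \textit{Markov Process. Related Fields} \textbf{7} (2001), 383--417.
\item[{[Le]}] Lebl\'e, T., Logarithmic, Coulomb and Riesz energy of point processes. \textit{J. Stat. Phys.} \textbf{162} (2016), 887--923.
\item[{[LS]}] Lebl\'e, T. and Serfaty, S., Large deviation principle for empirical fields of log and Riesz gases. \textit{Invent. Math.} \textbf{210} (2017), 645--757.
\item[{[PS]}] Peilen, L. and Serfaty, S., Local laws and fluctuations for super-Coulombic Riesz gases. arXiv:2511.18623.
\item[{[RS1]}] Rosenzweig, M. and Serfaty, S., Modulated logarithmic Sobolev inequalities and generation of chaos. arXiv:2307.07587.
\item[{[RS2]}] Rosenzweig, M. and Serfaty, S., Sharp commutator estimates of all order for Coulomb and Riesz modulated energies. arXiv:2407.15650.
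\item[{[S]}] Serfaty, S., Mean field limit for Coulomb-type flows, with an appendix by M. Duerinckx and S. Serfaty. \textit{Duke Math. J.} \textbf{169} (2020), 2887--2935.
\item[{[T]}] Thoma, E., Overcrowding and separation estimates for the Coulomb gas. \textit{Comm. Pure Appl. Math.} \textbf{77} (2024).
\item[{[V]}] Varadhan, S. R. S., Scaling limits for interacting diffusions. \textit{Commun. Math. Phys.} \textbf{135} (1991), 313--353.
\item[{[Y]}] Yau, H.-T., Relative entropy and hydrodynamics of Ginzburg--Landau models. \textit{Lett. Math. Phys.} \textbf{22} (1991), 63--80.
\end{itemize}
}
\end{document}
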